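\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Unique determination of a piecewise analytic medium of polyhedral type by a single incoming wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a variable real refractive index in $\R^N$, $N\ge2$, from the far-field pattern of one arbitrary incoming wave at a fixed frequency. We prove that these data determine both the interfaces and the values of a piecewise analytic medium with disjoint polyhedral interfaces, provided that the index jumps at the edges. No convexity is needed, and the total field may vanish at the edges. Interfaces may also meet, under explicit generic conditions. This establishes, for such media, a conjecture of Bl{\aa}sten and Liu on piecewise polynomial indices. Examples show that the jump condition cannot be dropped.

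\medskip\noindent{\bf Keywords}: Uniqueness, inverse medium scattering, one incoming wave, variable refractive index, logarithmic edge singularities.
\end{abstract}

\section{Introduction and main results}\label{sec:1}
Let a time-harmonic wave $u^{in}$ illuminate a non-absorbing inhomogeneity in $\R^N$, $N\ge2$. The wavenumber $\kappa>0$ is fixed, and $u^{in}$ may be any non-trivial solution of $\Delta u^{in}+\kappa^2u^{in}=0$ in $\R^N$, for instance a plane wave. The refractive index $q\in L^\infty(\R^n)$, $n=N$, is real and equals $1$ outside a bounded set. The total field $u=u^{in}+u^{sc}$ satisfies
\begin{equation}\label{eq:H}
\Delta u+\kappa^2qu=0\quad\mbox{in }\R^N,\qquad
\lim_{|\bx|\to\infty}|\bx|^{\frac{N-1}2}\big(\partial_{|\bx|}u^{sc}-i\kappa u^{sc}\big)=0,
\end{equation}
uniformly in $\hat\bx=\bx/|\bx|$. The \emph{far-field pattern} $u^\infty$ is defined by
\[
u^{sc}(\bx)=|\bx|^{-\frac{N-1}2}e^{i\kappa|\bx|}\big\{u^\infty(\hat\bx)+O(1/|\bx|)\big\}.
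\]
We ask whether this one function of $N-1$ variables determines $q$, a function of $N$ variables.

We call $q$ \emph{piecewise analytic} if finitely many hyperplanes cut $\R^N$ into open cells, on each of which $q$ agrees with a function that is real-analytic near the closure of the cell. The hyperplanes are unknown, and indices that agree almost everywhere are identified.

Consider Cartesian coordinates $\bx=(x,y)\in\R^2\times\R^{N-2}$ centred at a point $P$, and write $x=(r\cos\theta,r\sin\theta)$. For $N=2$ the variable $y$ is absent. We call $P$ an \emph{edge point} of $q$ if, near $P$ and in suitable such coordinates,
\[
q=Q_k\quad\mbox{for }\theta_k<\theta<\theta_{k+1},\qquad k=1,\dots,K,\qquad\theta_{K+1}=\theta_1+2\pi,
\]
where $Q_1,\dots,Q_K=:Q_0$ are analytic near $P$, no \emph{jump} $Q_k-Q_{k-1}$ vanishes identically, and the \emph{faces} $\{\theta=\theta_k\}$ do not all lie in one hyperplane. We denote the Taylor expansion in $x$ and the angular Fourier coefficients by
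\[
q\sim\sum_{s\ge0}r^sq_s(\theta,y),\qquad
\hat f(l)=[f]^\wedge(l)=\frac1{2\pi}\int_0^{2\pi}f(\theta)e^{-il\theta}\,d\theta .
\]
The edge point $P$ is \emph{regular} if the following conditions hold at $P$.
\begin{itemize}
\item[(R1)] No jump is zero.
\item[(R2)] $\hat q_0(2)\ne0$, and $|\hat q_0(2l)|\neq|\hat q_0(2)|$ for all integers $l\ge2$.
\item[(R3)] At least one of the following is true:
\begin{itemize}
\item[(a)] $K=2$;
\item[(b)] all jumps are constant functions;
\item[(c)] $\hat q_1(3)\ne0$, and either no two faces are perpendicular or all angles between faces are multiples of $\pi/2$.
\end{itemize}
\end{itemize}
When only two materials meet ($K=2$), (R1) is the only restriction. Indeed, the indicator function of an arc $I$ of length $\beta\in(0,2\pi)\setminus\{\pi\}$ satisfies
\begin{equation}\label{eq:arc}
|\hat\chi_I(2l)|=\frac{|\sin l\beta|}{2\pi l}<\frac{|\sin\beta|}{2\pi}=|\hat\chi_I(2)|,\qquad l\ge2 .
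\end{equation}
A piecewise analytic index is \emph{admissible} if almost every edge point, with respect to $(N-2)$-dimensional Hausdorff measure, is regular. In the plane this means every edge point. Our main result is the following.

\begin{theorem}\label{TH}
If two admissible refractive indices produce the same far-field pattern for one incoming wave $u^{in}\not\equiv0$, then they coincide.
\end{theorem}

By a polyhedron we mean a bounded Lipschitz domain, not necessarily convex, whose boundary lies in finitely many hyperplanes. For interfaces that do not meet, the theorem takes a simple form.

\begin{corollary}\label{Cor1}
Consider the indices $q$ for which there are polyhedra $D_1,\dots,D_L$ with pairwise disjoint boundaries such that
\begin{itemize}
\item[(i)] on each component of $\R^N\setminus\bigcup\partial D_i$, $q$ agrees with a function that is real-analytic near the closure of the component;
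\item[(ii)] the jump of $q$ across $\partial D_i$ is non-zero almost everywhere on the edges of $D_i$ (at every vertex, if $N=2$).
\end{itemize}
Within this class, $q$ is determined by the far-field pattern of any one incoming wave. In particular, this pattern determines both $D$ and $f$ when $q=1+f\chi_D$, with $f$ analytic near $\overline D$ and non-zero on the edges of $D$.
\end{corollary}

Next let $\mathcal T$ be a \emph{mesh}, that is, a finite family of bounded convex $N$-dimensional polytopes with disjoint interiors. Let $\mathcal P_\ell(\mathcal T)$ be the finite-dimensional affine space of indices that are real polynomials of degree at most $\ell$ on each polytope and equal $1$ elsewhere.

\begin{corollary}\label{Cor2}
Almost every element of $\mathcal P_\ell(\mathcal T)$ is admissible in each of the following cases:
\begin{itemize}
\item[(i)] $\ell=0$ and $\mathcal T$ is arbitrary;
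\item[(ii)] $\mathcal T$ consists of boxes with sides parallel to fixed axes;
\item[(iii)] no two facets that share a set of dimension $N-2$ are perpendicular.
\end{itemize}
Every incoming wave distinguishes any two distinct admissible elements, even when their meshes and degrees differ.
\end{corollary}

Some condition at the edges is necessary.

\begin{proposition}\label{Prop}
Let $D=(-1,1)^N$ and $u^{in}=e^{i\kappa x_1}$. There is a real function $f\not\equiv0$, analytic near $\overline D$, such that $q=1+f\chi_D$ is positive and $u^\infty\equiv0$. If complex indices are allowed, there is also a polynomial $f\not\equiv0$ with $u^\infty\equiv0$.
\end{proposition}

Single-wave results for penetrable media grew out of the discovery that corners always scatter \cite{BPS,EH15,PSV}. One far-field pattern is known to determine the support of a convex polygonal or polyhedral medium, and the convex hull in the non-convex case \cite{EH15,HSV,EH18}. Ruff and Xiao \cite{RX} recently extended the recovery of the convex hull to planar corners that are split between two materials.

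The closest earlier work is that of Bl{\aa}sten and Liu \cite{BL}. They recovered the values of the index at the vertices of a convex support. They also recovered piecewise \emph{constant} indices, either on a known mesh or on nested convex polyhedra. Their indices may be complex, but the total field must not vanish at the vertices. In \cite[Section 1.2]{BL} they conjectured that one or a few plane waves should determine more general media, such as piecewise polynomial ones. Corollaries \ref{Cor1} and \ref{Cor2} confirm this with one wave for real admissible indices, even for analytic pieces, and they make no assumption on the total field. Proposition \ref{Prop} shows that the one-wave statement fails for unrestricted complex piecewise polynomials.

Two recent results are complementary to ours. Alberti, Poletti, Sanna and Santacesaria \cite{APSS} identify media in finite-dimensional classes from finitely many random measurements. Harrach \cite{Ha} identifies piecewise polynomial conductivities from one generic boundary current. In Theorem \ref{TH} the class is infinite-dimensional and the incoming wave is arbitrary.

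Our starting point is the method used by Hu, Li and Zou \cite{HLZ} for rectangles in TE polarization, which builds on \cite{EH15}. There, uniqueness is reduced to a local problem for two fields with the same Cauchy data on a corner. That problem is then solved by induction on the coefficients of a series expansion. We run such an induction on the logarithmic terms of the singular expansion at an edge; see Remark \ref{Rem}.

\begin{remark}\label{facts}
We use the following standard facts. Problem \eqref{eq:H} has a unique solution in $H^2_{loc}(\R^N)$. Equal far-field patterns give equal fields outside a large ball (Rellich's lemma), and an entire radiating solution of the Helmholtz equation is zero; see \cite{CK}. Moreover, an $H^2_{loc}$ solution of $\Delta u+Vu=0$, $V\in L^\infty$, in a connected open set is zero if it vanishes to infinite order at one point \cite[Section 17.2]{Ho}. In particular, the total field vanishes identically on no open set.
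\end{remark}

Section \ref{sec:2} derives the above results from a local statement, Lemma \ref{Lem}. That lemma is proved in Section \ref{sec:3}.

\section{Proofs of the main results}\label{sec:2}
Admissibility is invariant under dilations. We therefore take $\kappa=1$, except in the proof of Proposition \ref{Prop}.

\begin{lemma}\label{Lem}
Let $q,\tilde q$ be admissible and let $\Omega=B\times Y$, where $B=\{|x|<\varepsilon\}$ and $Y\subset\R^{N-2}$ is a ball. Suppose that finitely many half-hyperplanes $\{\theta={\rm const}\}$ cut $\Omega$ into wedges, on each of which $q$ and $\tilde q$ agree with functions analytic near $\overline\Omega$. Let $S=\{0\le\theta\le\omega\}$ with $0<\omega<\pi$. Assume that $q=\tilde q$ in $\Omega\setminus S$ but $q\not\equiv\tilde q$ in $\Omega$. If $u,\tilde u\in H^2(\Omega)$ satisfy
\[
\left\{\begin{array}{ll}
\Delta u+qu=0,\quad\Delta\tilde u+\tilde q\tilde u=0&\mbox{in }\Omega,\\
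u=\tilde u&\mbox{in }\Omega\setminus S,
\end{array}\right.
\]
then $u=\tilde u=0$ in $\Omega$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{TH}]
Suppose that $q\ne\tilde q$ have the same far-field pattern, and let $u,\tilde u$ be the total fields. Use one family of hyperplanes for both indices. Then $u$ and $\tilde u$ are analytic in each cell. Let $\Sigma$ be the union of the closures of the cells in which $u\not\equiv\tilde u$. By Rellich's lemma, $\Sigma$ is bounded. In every other cell $(q-\tilde q)u=0$, and hence $q=\tilde q$. Thus $\Sigma\neq\emptyset$.

Choose a two-dimensional plane $\Pi$ that meets the interior of $\Sigma$ and misses all intersections of the hyperplanes that have codimension at least three. Almost every translate of a given plane has the latter property. Let $P$ be a vertex of the convex hull of $\Sigma\cap\Pi$, and let $E$ be the intersection of all hyperplanes of the family through $P$. Near $P$, the set $\Sigma$ is invariant under translations along $E$. Since $P$ is an extreme point, $E\cap\Pi=\{P\}$. Hence $E$ has codimension exactly two.

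Take coordinates centred at $P$ with $E=\{x=0\}$. The projection $(x,y)\mapsto x$ maps $\Pi$ isomorphically onto $\R^2$. Consequently, in a small cylinder $\Omega$ around $P$, the set $\Sigma$ lies in a wedge $S$ of opening less than $\pi$. We have $q\not\equiv\tilde q$ in $\Omega$, since otherwise unique continuation would give $u=\tilde u$ in $\Omega$, contrary to $P\in\Sigma$. Lemma \ref{Lem} now gives $u=0$ in $\Omega$, which contradicts Remark \ref{facts}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
A Lipschitz boundary locally has exactly two sides. So every edge point of $q$ lies on an edge of some $D_i$ and has $K=2$. By (ii) and \eqref{eq:arc}, $q$ is admissible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2}]
The edge points lie in the $(N-2)$-dimensional faces of the polytopes. Up to a null set, these faces consist of finitely many flat pieces $F$ along which the wedge structure of $\mathcal T$ is constant. Fix $F$. Consider the jumps across the facets containing $F$, the numbers $|\hat q_0(2)|^2$ and $|\hat q_0(2l)|^2-|\hat q_0(2)|^2$ for $l\ge2$, and, if $\ell\ge1$, the number $|\hat q_1(3)|^2$. These are countably many polynomials in the coefficients of $q$ and the point $P\in F$.

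None of them is the zero polynomial. This is clear for the jumps. For the others, let $q-1$ be a constant or a linear function of $x$ on one polytope with an edge along $F$, and zero elsewhere. Then apply \eqref{eq:arc}, noting that
\begin{equation}\label{eq:lin}
\big[(ze^{i\theta}+\bar ze^{-i\theta})\chi_I\big]^\wedge(3)=z\hat\chi_I(2)+\bar z\hat\chi_I(4)\ne0\qquad\mbox{for }z\ne0 .
\end{equation}
By Fubini's theorem, for almost every $q$ all these quantities are non-zero at almost every $P$. Condition (R3) then holds through (b) if $\ell=0$, and through (c) otherwise. The last assertion is Theorem \ref{TH}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
We prescribe the field and solve for the index. This is a familiar device in optics; see \cite{KHP} for the phase--amplitude version used here. Put $g=\prod_{i=1}^N(1-x_i^2)$ and $\Phi=x_1+\varepsilon x_1g^4$, with $\varepsilon>0$ small. The problem
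\[
2\nabla\Phi\cdot\nabla\psi=-\Delta\Phi,\qquad\psi|_{x_1=-1}=0,
\]
has a real-analytic solution near $\overline D$, obtained by integrating along the characteristics, which are graphs over the $x_1$-axis. Since $\Phi$ is odd in $x_1$, these graphs and $\psi$ are even in $x_1$. Hence $\psi=0$ on $\{x_1=1\}$ as well. The lateral faces of $D$ are unions of characteristics, and $\Delta\Phi$ vanishes on $\partial D$ together with its gradient. It follows that $\psi=0$ and $\nabla\psi=0$ on $\partial D$.

Set $u=e^{\psi+i\kappa\Phi}$ in $D$ and $u=u^{in}$ elsewhere. Then $u\in H^2_{loc}$ solves \eqref{eq:H} with
\[
q=|\nabla\Phi|^2-\kappa^{-2}\big(\Delta\psi+|\nabla\psi|^2\big)=1+O(\varepsilon)\quad\mbox{in }D.
\]
Likewise, the choice $u=u^{in}e^{p}$ in $D$, with $p=\varepsilon g^2$, gives the polynomial
$q=1-\kappa^{-2}(\Delta p+|\nabla p|^2+2i\kappa\partial_1p)$. In both cases $u^\infty=0$, and $q\not\equiv1$ because $u\not\equiv u^{in}$.
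\end{proof}

\begin{remark}\label{Rem}
In \cite{EH15,HLZ} one of the two fields is analytic at the corner, so Taylor series suffice. In Lemma \ref{Lem} both fields may be singular, and their expansions contain powers of $\log r$. Formal differentiation with respect to $\log r$ preserves both equations and the equality of the fields outside $S$. By (R2) it never annihilates the expansion. One measurement thus yields infinitely many pairs of formal solutions with unbounded angular frequencies, and these replace the many incoming waves that are normally needed.
\end{remark}

\section{Proof of Lemma \ref{Lem}}\label{sec:3}
We argue by contradiction. Taking real or imaginary parts and using unique continuation, we may assume that $u$ and $\tilde u$ are real and that neither vanishes identically on any open set. We may shrink $B$ and $Y$ at will. Put $\delta=q-\tilde q$. After a rotation and another use of unique continuation, $S$ is the smallest wedge outside which $\delta$ vanishes.

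At least one of the indices has edge points along $\{x=0\}$. To see this, let $\delta^\theta$ be the analytic function that represents $\delta$ in the direction $\theta$. If neither index had an edge, $\delta^\theta+\delta^{\theta+\pi}$ would be independent of $\theta$. Since $\omega<\pi$, both summands vanish for some $\theta$, and at least one vanishes for every $\theta$. This would force $\delta\equiv0$. By symmetry, we assume that $q$ has an edge.

We first expand the fields. Expansions of this kind are classical \cite{Ko}, and they were computed in \cite{Da} for a piecewise constant coefficient on a planar sector. We include a proof of the version we need. Put $t=\log r$ and
\[
L_M=(M+\partial_t)^2+\partial_\theta^2,\qquad\mbox{so that}\qquad\Delta_x\big(r^MZ(t,\theta,y)\big)=r^{M-2}L_MZ .
\]
Let $\mathcal A$ consist of the finite sums of real products $t^kf(\theta)g(y)$, where $k\geq 0$ is an integer, $f\in W^{2,\infty}$ is $2\pi$-periodic and $g$ is smooth.

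\begin{lemma}\label{lem:exp}
There are unique $U_M\in\mathcal A$, $M\ge0$, such that $u-\sum_{k\le M}r^kU_k=O(r^{M+1/2})$ for every $M$. They are not all zero, $U_0$ depends only on $y$, and
\begin{equation}\label{eq:rec}
L_MU_M=-\Delta_yU_{M-2}-\sum_{s\ge0}q_sU_{M-2-s},
\end{equation}
where terms with a negative index are zero.
\end{lemma}

\begin{proof}
All $y$-derivatives of $q$ are bounded. Difference quotients in $y$ and interior $W^{2,p}$ estimates therefore show that all $y$-derivatives of $u$ are of class $C^1$. After shrinking $\Omega$ they are bounded, and $\Delta_xu=-(\Delta_y+q)u$ in $B$ for each $y$. Every $O$-term below is uniform in $y$ and remains valid after differentiation in $y$.

Suppose that $U_0,\dots,U_{M-1}$ have been found. Choose $Z\in\mathcal A$ such that $L_MZ$ is the right-hand side of \eqref{eq:rec}, with $Z=0$ if $M\le1$. This is possible for the following reason. On the span of $e^{\pm iM\theta}$ we have $L_M=\partial_t(2M+\partial_t)$, which is surjective on polynomials in $t$. On the orthogonal complement, $M^2+\partial_\theta^2$ is invertible, while $\partial_t$ is nilpotent on polynomials of bounded degree.

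The function $v=u-\sum_{k<M}r^kU_k-r^MZ$ is bounded and is $O(r^{M-1/2})$. In $B\setminus\{0\}$ it satisfies $\Delta_xv=F$ with $F=O(r^{M-3/2})$. Identifying $\R^2$ with $\mathbb C$, set
\[
v_1(x,y)=\frac1{2\pi}\int_B\Big(\log\Big|1-\frac x\xi\Big|+\re\sum_{k=1}^M\frac{x^k}{k\xi^k}\Big)F(\xi,y)\,dA(\xi).
\]
Then $\Delta_xv_1=F$. For $|x|=1$, the kernel times $|\xi|^{M-3/2}$ is integrable over $\R^2$, so scaling gives $v_1=O(r^{M+1/2})$. The bounded function $v-v_1$ is harmonic in $B\setminus\{0\}$, hence in $B$, and it is $O(r^{M-1/2})$. It therefore equals $2r^M\re(a(y)e^{iM\theta})+O(r^{M+1})$ with $a$ smooth. Take $U_M=Z+2\re(ae^{iM\theta})$.

The asymptotics of $u$ along a ray determine the $U_M$ on that ray, which gives uniqueness. If all $U_M$ were zero, $u$ would vanish to infinite order at a point, and hence identically.
\end{proof}

We record some properties of $L_M$. Let $M\ge1$ and $Z\in\mathcal A$, and suppose that $F=L_MZ$ is independent of $t$. Taking Fourier coefficients in $\theta$ shows that
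\begin{equation}\label{eq:ker}
Z=2\re\big(a(y)e^{iM\theta}\big)\ \mbox{ if }F=0,\qquad\quad
\partial_tZ=\frac1M\re\big(\hat F(M)e^{iM\theta}\big)\ \mbox{ in general.}
\end{equation}
In particular, if $Z$ vanishes for $\theta$ in an arc, then $\partial_tZ=0$ and $\hat F(M)=0$. If in addition $F=0$, then $Z=0$.

Let $\tilde U_M$ be the coefficients of $\tilde u$, and define
\[
U^j_M=\partial_t^jU_M,\qquad W^j_M=\partial_t^j(U_M-\tilde U_M),\qquad j\ge0 .
\]
The coefficients of \eqref{eq:rec} do not depend on $t$, so each sequence $(U^j_M)_M$ satisfies \eqref{eq:rec}. Moreover $W^j_M=0$ for $\theta\notin[0,\omega]$, and
\begin{equation}\label{eq:recW}
L_MW^j_M=-\Delta_yW^j_{M-2}-\sum_{s\ge0}\tilde q_sW^j_{M-2-s}-\sum_{s\ge0}\delta_sU^j_{M-2-s}.
\end{equation}
Let $m$ and $n_0$ be the least indices with $\delta_m\not\equiv0$ and $U_{n_0}\not\equiv0$. We write
\[
\Gamma=\hat q_0(2),\qquad\gamma=\Gamma/\bar\Gamma,\qquad n=n_j=n_0+2j .
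\]
Since $\Gamma$ and $\delta_m$ are analytic in $y$, we can shrink $Y$ so that $\Gamma(y)$, $\delta_m(\cdot,y)$ and $U_{n_0}(\cdot,y)$ are non-zero for every $y\in Y$. Call $y$ \emph{good} if $(0,y)$ is regular for each of the two indices that has an edge there. Good points are dense in $Y$.

\begin{lemma}\label{lem:chain}
For every $j\geq0$ we have $U^j_M=0$ for $M<n$, and
\[
U^j_n=2\re(a_je^{in\theta}),\qquad U^j_{n+1}=2\re(b_je^{i(n+1)\theta}),
\]
where the smooth functions $a_j(y)$ and $b_j(y)$ satisfy
\begin{align}
-2(n+2)a_{j+1}&=\Gamma a_j+\hat q_0(2n+2)\bar a_j,\label{eq:a}\\
-2(n+3)b_{j+1}&=\Gamma b_j+\hat q_0(2n+4)\bar b_j+\hat q_1(3)a_j+\hat q_1(2n+3)\bar a_j.\label{eq:b}
\end{align}
At good points, no $a_j$ vanishes. Furthermore, $W^j_M=0$ for $M<n+m+2$, the function $W^j_{n+m+2}$ is independent of $t$, and
\begin{gather}
\big((n+m+2)^2+\partial_\theta^2\big)W^j_{n+m+2}=-\delta_mU^j_n,\label{eq:W}\\
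\hat\delta_m(m+2)a_j+\hat\delta_m(2n+m+2)\bar a_j=0,\label{eq:C1}\\
\hat\delta_m(m+2)b_j+\hat\delta_m(2n+m+4)\bar b_j+\hat\delta_{m+1}(m+3)a_j+\hat\delta_{m+1}(2n+m+3)\bar a_j=0.\label{eq:C2}
\end{gather}
\end{lemma}

\begin{proof}
Suppose that $U^j_M=0$ for $M<n$, as is the case for $j=0$. By \eqref{eq:rec} and \eqref{eq:ker}, $U^j_n$ and $U^j_{n+1}$ have the stated form; if $n=0$ we take $a_0$ real. They are independent of $t$, so $U^{j+1}_M=0$ for $M<n+2$. Next,
\[
L_{n+2}U^j_{n+2}=-(\Delta_y+q_0)U^j_n,\qquad
L_{n+3}U^j_{n+3}=-(\Delta_y+q_0)U^j_{n+1}-q_1U^j_n ,
\]
and \eqref{eq:ker} gives \eqref{eq:a} and \eqref{eq:b}. At a good point, (R2) shows that $a_j\neq0$ implies $a_{j+1}\neq0$ when $n\ge1$. When $n=0$, we have $a_1=-\Gamma a_0/2\ne0$.

Induction on $M$ in \eqref{eq:recW}, using the observation after \eqref{eq:ker}, gives $W^j_M=0$ for $M<n+m+2$. At the next two orders, the right-hand sides of \eqref{eq:recW} are $-\delta_mU^j_n$ and $-\delta_mU^j_{n+1}-\delta_{m+1}U^j_n$. The same observation yields \eqref{eq:W}--\eqref{eq:C2}.
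\end{proof}

Dropping $j=0$ and renumbering if necessary, we assume from now on that $n_0\ge1$. At a good point, put $\eta_j=a_j/\bar a_j$ and $\rho_j=b_j/a_j$. Equations \eqref{eq:a} and \eqref{eq:b} give
\begin{equation}\label{eq:rho}
\begin{split}
&\Big[\Gamma\Big(\frac{n+3}{n+2}\rho_{j+1}-\rho_j\Big)-\hat q_1(3)\Big]\eta_j\\
&\qquad+\Big[\frac{n+3}{n+2}\hat q_0(2n+2)\rho_{j+1}-\hat q_0(2n+4)\bar\rho_j-\hat q_1(2n+3)\Big]=0 .
\end{split}
\end{equation}
Since $\hat q_s(l)=O(1/l)$, we obtain, as $j\to\infty$,
\begin{equation}\label{eq:slow}
\eta_{j+1}=\gamma\eta_j+O(1/j),\qquad
\rho_{j+1}=\rho_j+\hat q_1(3)/\Gamma+O\big((1+|\rho_j|)/j\big).
\end{equation}

We shall use two elementary facts repeatedly. First, for a piecewise smooth $f$, integration by parts gives
\begin{equation}\label{eq:ibp}
2\pi\hat f(l)\sim\sum_{s\ge0}(il)^{-s-1}\sum_\phi\big(f^{(s)}(\phi+)-f^{(s)}(\phi-)\big)e^{-il\phi},\qquad l\to\infty .
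\end{equation}
Second, for distinct $\lambda_1,\dots,\lambda_p\in\mathbb C$, the invertibility of the Vandermonde matrix gives
\begin{equation}\label{eq:vdm}
\max_k|z_k|\le C\max_{0\le s<p}\Big|\sum_{k=1}^pz_k\lambda_k^s\Big|,\qquad z\in\mathbb C^p .
\end{equation}

\begin{lemma}\label{lem:pair}
Put $l_*=2n_0+m+2$. For all $y\in Y$ and $j\ge0$,
\begin{equation}\label{eq:van}
\hat\delta_m(m+2)=0,\qquad\hat\delta_m(l_*+4j)=0 .
\end{equation}
The break points of $\delta_m(\cdot,y)$, that is, the angles where it is not smooth, form a non-empty union of pairs $\{\phi,\phi+\pi/2\}$. The index $\tilde q$ also has an edge along $\{x=0\}$.
\end{lemma}

\begin{proof}
At a good point, \eqref{eq:C1} gives $|\hat\delta_m(m+2)|=|\hat\delta_m(l_*+4j)|$ for every $j$. The right-hand side tends to zero. This proves \eqref{eq:van} at good points, and by continuity everywhere.

Apply \eqref{eq:ibp} with $l=l_*+4j$, and use \eqref{eq:vdm} with the nodes $e^{-4i\phi}$, successively for $s=0,1,\dots$. We find that the jumps of $\delta_m^{(s)}$, weighted by $e^{-il_*\phi}$, sum to zero over each class of angles modulo $\pi/2$. So no class contains exactly one break point, and none contains more than two because $\omega<\pi$. Break points exist because $\delta_m$ is non-zero, piecewise analytic, and zero on an arc.

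Finally, $\hat\delta_0(2)=0$ whether $m=0$ or $m\ge1$, so $[\tilde q_0]^\wedge(2)=\Gamma\ne0$. This coefficient would vanish if $\tilde q$ had no edge.
\end{proof}

It remains to exclude perpendicular pairs of break points. They occur at right angles, and also for two sectors with a common bisector and supplementary openings. The latter ambiguity was noted for sources in \cite{RX}. We exclude both by going two orders further in \eqref{eq:recW}.

\begin{lemma}\label{lem:second}
Let $\nu=n+m+4$ and $H=U^j_n$. Let $V$ be any solution of $((n+2)^2+\partial_\theta^2)V=-q_0H$ on $[0,\omega]$. Then
\begin{equation}\label{eq:C3}
\begin{split}
0={}&-2i\,\bar a_{j+1}\,[\theta\delta_m]^\wedge(2n+m+6)
+\Big[\frac{\Delta_y(\delta_mH)}{4(n+m+3)}-\frac{\delta_m\Delta_yH}{4(n+1)}\Big]^\wedge(\nu)\\
&+\big[\tilde q_0W^j_{\nu-2}+\delta_mV+\delta_{m+1}U^j_{n+1}+\delta_{m+2}H\big]^\wedge(\nu).
\end{split}
\end{equation}
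\end{lemma}

\begin{proof}
Equation \eqref{eq:recW} with $M=\nu$ reads
\begin{equation}\label{eq:nu}
L_\nu W^j_\nu+(\Delta_y+\tilde q_0)W^j_{\nu-2}+\delta_mU^j_{n+2}+\delta_{m+1}U^j_{n+1}+\delta_{m+2}H=0 .
\end{equation}
We take its $\nu$-th Fourier coefficient. The function $\partial_tW^j_\nu=W^{j+1}_\nu$ is independent of $t$, is supported in $[0,\omega]$, and satisfies \eqref{eq:W} with $j+1$ in place of $j$. Testing that equation with $\theta e^{-i\nu\theta}$ gives
\[
[L_\nu W^j_\nu]^\wedge(\nu)=2\nu\,[W^{j+1}_\nu]^\wedge(\nu)=-i\,[\theta\delta_mU^{j+1}_{n+2}]^\wedge(\nu).
\]
Testing \eqref{eq:W} itself with $e^{-i\nu\theta}$ gives
\begin{equation}\label{eq:What}
[W^j_{\nu-2}]^\wedge(\nu)=\frac{[\delta_mH]^\wedge(\nu)}{4(n+m+3)} .
\end{equation}
Next, $((n+2)^2+\partial_\theta^2)U^j_{n+2}=-2(n+2)U^{j+1}_{n+2}-(\Delta_y+q_0)H$. Hence, on $[0,\omega]$ and up to multiples of $e^{\pm i(n+2)\theta}$,
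\[
U^j_{n+2}=i\theta\big(a_{j+1}e^{i(n+2)\theta}-\bar a_{j+1}e^{-i(n+2)\theta}\big)-\frac{\Delta_yH}{4(n+1)}+V .
\]
By \eqref{eq:van}, those multiples contribute nothing. Insert the last three formulas into \eqref{eq:nu}. The two terms containing $a_{j+1}$ cancel, the two containing $\bar a_{j+1}$ add, and \eqref{eq:C3} follows.
\end{proof}

In both of the cases below we shall find that
\begin{equation}\label{eq:prod}
\hat q_0(2l)=c(y)\,\sigma_l,\qquad l\ge1,
\end{equation}
with constants $\sigma_l=O(1/l)$ and a real-analytic function $c$ without zeros. We then write $a_j=C_jc^j\alpha_j$, where $C_0=1$ and $C_{j+1}=-C_j/(2n+4)$. Equation \eqref{eq:a} becomes
\begin{equation}\label{eq:alpha}
\alpha_{j+1}=\sigma_1\alpha_j+\sigma_{n+1}\bar\alpha_j .
\end{equation}
The operator $T_j\alpha:=c^{-j}\Delta_y(c^j\alpha)$ is a quadratic polynomial in $j=(n-n_0)/2$. Therefore
\begin{equation}\label{eq:T}
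T_j=A+(n+1)A'+(n+1)^2\frac{|\nabla c|^2}{4c^2},
\end{equation}
where $A$ and $A'$ are real differential operators in $y$ that do not depend on $j$. For $N=2$, these operators and $\nabla c$ are zero.

\begin{lemma}\label{lem:m1}
The case $m\ge1$ is impossible.
\end{lemma}

\begin{proof}
Fix a good point. Since $q_0=\tilde q_0$, (R1) shows that $q$ and $\tilde q$ have the same faces. Two of these are perpendicular, by Lemma \ref{lem:pair}. If both indices satisfied (b), they would have the same jumps, and $\delta$ would vanish. So one of them satisfies (a) or (c), and all angles between faces are multiples of $\pi/2$.

Thus $\omega=\pi/2$, and no face lies in $(0,\pi/2)$. Since $q_0$ is constant on each quadrant, \eqref{eq:prod} holds with $\sigma_l=i/l$ for odd $l$ and $\sigma_l=0$ for even $l$. In particular, $\gamma=-1$.

If $f=\sum f_\mu e^{i\mu\theta}$ is a trigonometric polynomial on $(0,\pi/2)$ and is zero elsewhere, then for large $l$
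\begin{equation}\label{eq:quad}
2\pi\hat f(l)=\sum_\mu f_\mu\frac{1-i^{\mu-l}}{i(l-\mu)} .
\end{equation}
Similar formulas hold on the other quadrants. Since $2n_j$ is constant modulo $4$, all Fourier coefficients in \eqref{eq:C2} and \eqref{eq:rho} are rational functions of $n$ for large $j$. Write $\delta_m=\sum_{|\mu|\le m}z_\mu(y)e^{i\mu\theta}$ on $(0,\pi/2)$. By \eqref{eq:van} and \eqref{eq:quad},
\begin{equation}\label{eq:mu}
z_\mu=0\quad\mbox{unless}\quad\mu\equiv l_*\pmod 4 .
\end{equation}

{\bf Step 1}: $b_j=0$ for large $j$.

By \eqref{eq:C2} and \eqref{eq:van},
\[
\hat\delta_m(2n+m+4)\bar\rho_j=-\hat\delta_{m+1}(m+3)\eta_j-\hat\delta_{m+1}(2n+m+3).
\]
By \eqref{eq:quad} and \eqref{eq:mu}, the coefficient on the left is a non-zero rational function that tends to zero. If $\hat\delta_{m+1}(m+3)\ne0$, we would have $|\rho_j|\to\infty$ and $\rho_{j+1}/\rho_j\to-1$, contrary to \eqref{eq:slow}. Hence this coefficient vanishes, and $\rho_j=\rho(n)$ for large $j$, with $\rho$ rational.

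Both brackets in \eqref{eq:rho} are now rational in $n$. The sequence $\eta_j$ is not, since $\eta_{j+1}/\eta_j\to-1$. So both brackets vanish. One of $\hat q_0(2n+2)$ and $\hat q_0(2n+4)$ is zero, and the other is asymptotic to $\Gamma/n$. The second bracket therefore shows that $\rho$ is bounded at infinity. The first bracket then gives $\hat q_1(3)=0$ and
\[
(n+3)\rho(n+2)-(n+2)\rho(n)=0.
\]
If $\rho\sim Cn^k$ with $C\ne0$ and $k\in\Z$, the left-hand side is asymptotic to $(2k+1)Cn^k\neq0$. Hence $\rho\equiv0$.

{\bf Step 2}: Equation \eqref{eq:C3} contains a pole that cannot cancel.

On $(0,\pi/2)$ we have $q_0=\tilde q_0=Q(y)$, so we may take $V=-QH/(4(n+1))$. By \eqref{eq:mu},
\[
-2i\,[\theta\delta_m]^\wedge(2n+m+6)=\frac12\sum_\mu\frac{z_\mu}{2n+m+6-\mu}.
\]
Let $\epsilon=1$ if $n_0$ is even and $\epsilon=0$ otherwise, so that $\alpha_{j+1}=i(\alpha_j+\epsilon\bar\alpha_j/(n+1))$. For a function $\alpha(y)$, put $F_s[\alpha]=\hat\delta_s(m+4)\alpha+\hat\delta_s(2n+m+4)\bar\alpha$. Divide \eqref{eq:C3} by $C_jc^j$, and use Step 1 and \eqref{eq:What}. At our good point we get $R[\alpha_j](n_j)=0$ for large $j$, where
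\[
\begin{split}
R[\alpha](n)={}&\frac{ic}{4(n+2)}\Big(\bar\alpha+\frac{\epsilon\alpha}{n+1}\Big)\sum_\mu\frac{z_\mu}{2n+m+6-\mu}\\
&+\frac{(T_j+Q)F_m[\alpha]}{4(n+m+3)}-\frac{F_m[(T_j+Q)\alpha]}{4(n+1)}+F_{m+2}[\alpha].
\end{split}
\]
By \eqref{eq:T} and \eqref{eq:quad}, $R[\alpha]$ is a rational function of $n$. It is real-linear in $\alpha$.

Since $\delta_m$ is real and non-zero, there is $\mu\in[0,m]$ with $z_\mu\ne0$ at our point. Put $n_*=(\mu-m)/2-3$. Then $-m-3<n_*\le-3$. The first term of $R[\alpha]$ has a pole at $n_*$ whenever $\alpha\ne0$ at our point, because $|\epsilon/(n_*+1)|<1$. By \eqref{eq:quad}, the other terms can have poles only at $n=-1$, at $n=-m-3$, and where $2n+m+4$ is an integer not congruent to $l_*+2$ modulo $4$. But $2n_*+m+4=\mu-2\equiv l_*+2$. Consequently,
\begin{equation}\label{eq:inj}
R[\alpha]\equiv0\quad\Longrightarrow\quad\alpha=0\mbox{ at our point.}
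\end{equation}

If $n_0$ is odd, then $\alpha_j=i^ja_0$. So $R[a_0]\equiv0$, which contradicts \eqref{eq:inj}.

Let $n_0$ be even. For even $j$, two steps of the recursion give $\alpha_j=\xi_j\re a_0+i\zeta_j\im a_0$, where $\xi_0=\zeta_0=1$ and
\[
\xi_{j+2}=-\frac{(n+2)^2}{(n+1)(n+3)}\xi_j,\qquad
\zeta_{j+2}=-\frac{n(n+4)}{(n+1)(n+3)}\zeta_j .
\]
Thus $\xi_jR[\re a_0](n_j)+\zeta_jR[i\im a_0](n_j)=0$ for large even $j$. If $R[i\im a_0]\not\equiv0$, then $\zeta_j/\xi_j=X(n_j)$ for a non-zero rational function $X$, and
\[
\frac{X(n+4)}{X(n)}=\frac{n(n+4)}{(n+2)^2}.
\]
Sum the orders of both sides over the points of $2+4\Z$. The left-hand side gives $0$ and the right-hand side gives $-2$, which is absurd. Hence $R[i\im a_0]\equiv0$, and then $R[\re a_0]\equiv0$. By \eqref{eq:inj}, $a_0=0$ at our point, a contradiction.
\end{proof}

\begin{lemma}\label{lem:m0}
The case $m=0$ is impossible.
\end{lemma}

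\begin{proof}
At a given $y$, the step function $\delta_0$ has break points $\phi_k$ and $\phi_k+\pi/2$, where $0\le\phi_1<\dots<\phi_p<\pi/2$. Here $p\ge2$. Otherwise $\delta_0$ would be a multiple of the indicator function of a quadrant, contrary to $\hat\delta_0(2)=0$. The numbers $\lambda_k=e^{-4i\phi_k}$ are distinct, so
\begin{equation}\label{eq:nonres}
\lambda_k\ne\gamma\ \mbox{ for some }k;\qquad\mbox{for this }k,\quad\Gamma e^{2i\phi_k}\notin\R .
\end{equation}
Write $l=l_j=2n+4$. Let $J_k\ne0$ and $J_k'$ be the jumps of $\delta_0$ at $\phi_k$ and $\phi_k+\pi/2$. The proof of Lemma \ref{lem:pair} gives $J'_ke^{-il_*\pi/2}=-J_k$, and we have $l+2\equiv l_*\pmod4$. Integrating by parts and using $\hat\delta_0(l+2)=0$, we obtain
\begin{equation}\label{eq:d0}
\hat\delta_0(l)=\frac1{\pi il}\sum_kJ_ke^{-il\phi_k},\qquad
[\theta\delta_0]^\wedge(l+2)=-\frac1{4i(l+2)}\sum_kJ_ke^{-i(l+2)\phi_k}.
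\end{equation}

{\bf Step 1}: $\delta_1=0$, \eqref{eq:prod} holds, and $\delta_0=c(y)g(\theta)$ for a real step function $g$.

Fix a good point. By \eqref{eq:C2}, $\hat\delta_0(l)\bar\rho_j+\hat\delta_1(3)\eta_j=O(1/j)$. Replace $j$ by $j+s$, $0\le s\le p$, and use \eqref{eq:slow} and \eqref{eq:d0}. This gives
\[
\frac{\bar\rho_j}{\pi il_j}\sum_kJ_ke^{-il_j\phi_k}\lambda_k^s+\hat\delta_1(3)\eta_j\gamma^s
=O\Big(\frac1j+\frac{|\rho_j|}{j^2}\Big).
\]
Apply \eqref{eq:vdm} to the coefficient of a node $\lambda_k\ne\gamma$. We get $|\rho_j|=O(1+|\rho_j|/j)$, so $\rho_j$ is bounded. It follows that $\hat\delta_1(3)=0$, and \eqref{eq:slow} gives $\hat q_1(3)=0$. Hence $[\tilde q_1]^\wedge(3)=0$ too.

So neither index satisfies (c), and each satisfies (a) or (b). In either case, the jumps have zero $x$-gradient at our point; in case (a) this follows from \eqref{eq:lin}. Therefore $\delta_1$ is a single trigonometric polynomial. It vanishes on an arc, so it is zero. By continuity, $\delta_1=0$ for all $y\in Y$.

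In both cases (a) and (b), the jumps of $q_0$ are constant multiples of one function $c(y)$. Likewise, those of $\tilde q_0$ are constant multiples of one function $\tilde c(y)$. Since $\hat q_0(2)=[\tilde q_0]^\wedge(2)\ne0$, the function $c$ has no zeros and $\tilde c/c$ is constant. This completes Step 1.

{\bf Step 2}: Expansion of \eqref{eq:C3} up to $O(l^{-3})$.

By \eqref{eq:a} and \eqref{eq:d0}, the first term of \eqref{eq:C3} equals
\begin{equation}\label{eq:log}
-\frac{\bar a_j}{2l^2}\sum_kJ_k\,\overline{\Gamma e^{2i\phi_k}}\,e^{-il\phi_k}+O(|a_j|l^{-3}).
\end{equation}
The second term equals $C_jc^j\big(\hat g(4)E_j\alpha_j+\hat g(l)E_j\bar\alpha_j\big)$, where, by \eqref{eq:T},
\begin{equation}\label{eq:E}
E_j=\frac c4\Big(\frac{T_{j+1}}{n+3}-\frac{T_j}{n+1}\Big)=\frac{|\nabla c|^2}{8c}-\frac{2cA}{l^2-4}.
\end{equation}
Put $f=q_0\chi_{[0,\omega]}$ and $\tilde f=\tilde q_0\chi_{[0,\omega]}$. Choose
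\[
V(\theta)=\frac il\int_0^\theta\big(e^{i(n+2)(\theta-\phi)}-e^{-i(n+2)(\theta-\phi)}\big)f(\phi)H(\phi)\,d\phi ,
\]
and define $\tilde V$ in the same way from $\tilde f$. The function $W^j_{n+2}$ solves \eqref{eq:W} with zero Cauchy data at $\theta=0$. Hence $W^j_{n+2}=V-\tilde V$ on $[0,\omega]$, and
\[
\tilde q_0W^j_{n+2}+\delta_0V=fV-\tilde f\tilde V .
\]
We have $[fV]^\wedge(n+4)=I_1a_j+I_2\bar a_j$, with
\begin{align*}
I_1&=\frac i{2\pi l}\iint_{\phi<\theta}f(\theta)f(\phi)\big(e^{-2i\theta-2i\phi}-e^{-i(l+2)\theta+i(l-2)\phi}\big)\,d\phi\,d\theta,\\
I_2&=\frac i{2\pi l}\iint_{\phi<\theta}f(\theta)f(\phi)\big(e^{-2i\theta-i(l-2)\phi}-e^{-i(l+2)\theta+2i\phi}\big)\,d\phi\,d\theta .
\end{align*}
The first integrand in $I_1$ is symmetric in $\theta$ and $\phi$. In the second, the $\phi$-integral equals $f(\theta)e^{i(l-2)\theta}/(i(l-2))$ plus a step function of size $O(1/l)$ with fixed break points. In the first part of $I_2$, write the integral over $\phi<\theta$ as the integral over the square minus that over $\phi>\theta$, and interchange the variables in the latter. The results are
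\begin{equation}\label{eq:I}
I_1=\frac{\pi i}l\hat f(2)^2-\frac{[f^2]^\wedge(4)}{l^2}+O(l^{-3}),\qquad
I_2=\frac{2\pi i}l\hat f(2)\hat f(l-2)+\frac{\hat G_f(l)}{il},
\end{equation}
where $G_f(\theta)=2f(\theta)\int_0^\theta f(\phi)\cos2(\theta-\phi)\,d\phi$ is real. Since $f-\tilde f=\delta_0$, \eqref{eq:van} shows that the first terms of $I_1$ and $I_2$ are the same for $f$ and $\tilde f$.

By \eqref{eq:alpha}, all $\alpha_j$ lie in the finite-dimensional space spanned by the functions $a_0$ and $\bar a_0$. Fix a norm $\|\cdot\|$ on this space. Insert \eqref{eq:log}--\eqref{eq:I} and $\delta_1=0$ into \eqref{eq:C3}. At each $y$ we obtain
\begin{equation}\label{eq:final}
\hat h(4)\alpha_j+\frac{\mathcal D\alpha_j}{l^2}
+\bar\alpha_j\Big[\hat h(l)+\frac{\hat G(l)}{il}-\frac1{2l^2}\sum_kJ_k\,\overline{\Gamma e^{2i\phi_k}}\,e^{-il\phi_k}\Big]
=O\Big(\frac{\|\alpha_j\|}{l^3}\Big),
\end{equation}
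where
\[
h=\delta_2+\frac{|\nabla c|^2}{8c}\,g,\qquad G=G_f-G_{\tilde f},\qquad
\mathcal D=-2c\,\hat g(4)A-[f^2-\tilde f^2]^\wedge(4).
\]
None of $h$, $G$ and $\mathcal D$ depends on $j$.

{\bf Step 3}: The sum over $k$ in \eqref{eq:final} cannot be balanced.

The functions $h$ and $G$ are real and piecewise smooth in $\theta$, and $e^{-il\pi/2}=(-1)^{n_0}$ is real. So \eqref{eq:ibp} gives
\[
\hat h(l)+\frac{\hat G(l)}{il}=\sum_\phi\Big(\frac{r_1(\phi)}{il}+\frac{r_2(\phi)}{l^2}\Big)e^{-il\phi}+O(l^{-3}),
\]
where $\phi$ runs over a finite subset of $[0,\pi/2)$ containing all $\phi_k$, and the numbers $r_1(\phi)$ and $r_2(\phi)$ are \emph{real}.

Let $j\to\infty$ along a subsequence on which $\alpha_j/\|\alpha_j\|$ converges, say to $\alpha\ne0$. Fix $y$ with $\alpha(y)\ne0$. By \eqref{eq:alpha}, $\alpha_{j+s}/\|\alpha_j\|\to\sigma_1^s\alpha$ for every fixed $s\ge0$. Since $\sigma_1/\bar\sigma_1=\gamma$, at the point $y$ we have
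\[
\frac{\mathcal D\alpha_{j+s}}{\bar\alpha_{j+s}}\to\gamma^s\,\frac{\mathcal D\alpha}{\bar\alpha},\qquad
\frac{\|\alpha_{j+s}\|}{|\alpha_{j+s}|}=O(1).
\]
Write \eqref{eq:final} for $j+s$ and divide it by $\bar\alpha_{j+s}$. Passing to the limit gives $\hat h(4)=0$. Multiplying by $l_{j+s}$ and using \eqref{eq:vdm} gives $r_1\equiv0$. Finally, multiply by $l_{j+s}^2$ and use \eqref{eq:vdm} with the distinct nodes among $\gamma$ and the $e^{-4i\phi}$. We find that
\[
r_2(\phi_k)=\tfrac12J_k\,\overline{\Gamma e^{2i\phi_k}}\qquad\mbox{whenever }\lambda_k\ne\gamma .
\]
Since $r_2(\phi_k)$ and $J_k\neq0$ are real, this contradicts \eqref{eq:nonres}.
\end{proof}

Lemmas \ref{lem:m1} and \ref{lem:m0} exclude every value of $m$. This proves Lemma \ref{Lem}.

\begin{remark}
For $N=2$, once $m<\infty$ is known, the argument uses only the Taylor coefficients of the indices. Let $q=1+f\chi_D$, where $D$ is a convex polygon and $f\in C^\infty(\overline D)$ is real and non-zero at the vertices. One far-field pattern determines $D$ by \cite{EH18}. Our proof shows that it also determines the whole Taylor series of $f$ at each vertex.

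The assumption that $q$ is real enters our proof in an essential way, so absorbing media are not covered. We also leave open whether (R2) and (R3) can be removed at junctions of three or more faces, and whether several plane waves determine piecewise polynomial indices that are not admissible.
\end{remark}

\end{document}
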